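\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\FIC}{\mathcal{F}_{\mathrm{IC}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathsf{G}}

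\title{Hecke eigensheaves in the intersection cohomology of Igusa stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caraiani, Hamann and Zhang attach to a Shimura variety of PEL type a perverse sheaf $\FIC$ on $\Bun_G$. They conjecture that it is built from sheared Hecke eigensheaves for the local Arthur parameters of the discrete spectrum. We prove this for unitary Shimura varieties of any signature, compact or not, at split primes, for the part of $\FIC$ whose semisimple parameter is multiplicity free. Wild ramification, monodromy and a nontrivial Arthur $\SL_2$ are allowed. We construct the eigensheaves without assuming the categorical local Langlands conjecture, and we compute their stalks. This determines the corresponding part of every intersection cohomology group of every Igusa variety. We also show that at an inert prime $\FIC$ need not decompose over the discrete spectrum of the group.
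\end{abstract}

\maketitle

\section{Introduction}

The intersection cohomology of a Shimura variety is a direct sum over the discrete automorphic spectrum. According to Arthur, the degrees in which a summand lives are weights of its Arthur $\SL_2$. In \cite{CHZ}, Caraiani, Hamann and Zhang obtain this cohomology by applying a Hecke operator to a perverse sheaf $\FIC$ on the stack $\Bun_G$ of \cite{FS}. The stalks of $\FIC$ are the intersection cohomology groups of Igusa varieties.

Their paper ends with a conjecture \cite[\S1.4, \S7.5]{CHZ}, which they propose as the correct form of Fargues' local-global compatibility \cite[\S7]{Far}. The sheaf $\FIC$ should itself decompose over the discrete spectrum, and each piece should be a sum of direct summands of a \emph{sheared} Hecke eigensheaf. On such a sheaf, Hecke operators act with cohomological shifts given by the Arthur $\SL_2$. Even the existence of these sheaves has been conjectural. Bertoloni Meli and Koshikawa work on the stack of $L$-parameters \cite{BMK}, and passing to $\Bun_G$ requires the categorical local Langlands conjecture, which \cite{HM} proves for $\GL_n$ under an additional hypothesis.

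In this paper we construct the eigensheaves and prove the conjecture for unitary groups at split primes, when the local parameter is regular.

\subsection{The main theorem}
Let $\ell\neq p$ be primes and $\Lambda=\overline{\Q}_\ell\simeq\mathbb C$. Let $G$ be a product of groups $\mathrm{Res}_{E/\Q_p}\GL_n$ with $E/\Q_p$ unramified. A semisimple parameter $\phi$ of $G$ is \emph{regular} if, in each factor, it is a sum of pairwise non-isomorphic irreducible representations of $W_E$.

Let $\psi=\bigoplus\rho\boxtimes S_a\boxtimes S_b$ be an Arthur parameter of $G$, with each $\rho$ irreducible but not necessarily bounded. Restricting both copies of $\SL_2$ along $w\mapsto\mathrm{diag}(|w|^{1/2},|w|^{-1/2})$ gives a semisimple parameter $\phi$. We call $\psi$ \emph{regular} if $\phi$ is regular and no constituent of $\phi$ from one summand is the Tate twist by $1$ of a constituent from another. For bounded $\psi$ the second condition follows from the first. Each summand of a regular $\psi$ has $a=1$ or $b=1$, and the centralizer $S_\psi$ is a torus.

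Write $\pi_\psi$ for the representation of $G(\Q_p)$ attached to $\psi$. Let $h$ be the cocharacter $t\mapsto\mathrm{diag}(t^{-1},t)$ of the Arthur $\SL_2$. For a representation $V$ of $\widehat G$, let $V_d^k$ be the subspace of $h$-weight $k$ on which $S_\psi$ acts by the character $d$. The Weil group of the field of definition of $V$ acts on it through the $L$-parameter of $\pi_\psi$.

\begin{theorem}\label{thm:local}
Let $\psi$ be regular. There are perverse sheaves $X_{\psi,d}$ on $\Bun_G$, indexed by $d\in X^*(S_\psi)$ and with endomorphism ring $\Lambda$, such that $\F_\psi=\bigoplus_dX_{\psi,d}$ is universally locally acyclic (ULA) and the following hold.
\begin{enumerate}
\item (Neutral stalk) $i_1^*\F_\psi\simeq\pi_\psi$.
\item (Hecke operators) For every $V$ there is an isomorphism
\[T_VX_{\psi,d}\simeq\bigoplus_{d',k}X_{\psi,d+d'}\otimes V^k_{d'}[-k],\]
which is Weil-equivariant on perverse cohomology. In particular, $\F_\psi$ is a sheared Hecke eigensheaf.
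\item (Stalks) The stalks and costalks of $X_{\psi,d}$ are explicit sums of shifted irreducible representations, given in Corollary~\ref{cor:stalks}.
\end{enumerate}
\end{theorem}

We now turn to Shimura varieties.

\begin{assumption}\label{ass}
The field $F$ is a CM field unramified at $p$, containing an imaginary quadratic field in which $p$ splits. The group $\G/\Q$ is the unitary similitude group of a hermitian space over $F$, with its PEL Shimura datum. As in \cite{CHZ}, the boundary of the minimal compactification is empty or of codimension at least $2$.
\end{assumption}

Then $G=\G_{\Q_p}$ has the form above. Fix a neat tame level $K^p$ and an irreducible algebraic representation $\xi$ of $\G$. Let $\FIC$ be the associated sheaf on the open substack $U=\Bun_{G,\mu^{-1}}$. Write the Hecke operator $T_\mu$ of \cite{CHZ} as $T_V$, so that $H^k(i_1^*T_V\FIC)$ is the intersection cohomology $\IH^k$ at infinite level at $p$. The middle degree is $k=0$. The sheaf $\FIC$ is a direct sum of components $\F_{\mathrm{IC},\phi}$ indexed by semisimple parameters.

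\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, let $\phi$ be regular. Let $\pi_f=\pi^p\otimes\pi_p$ run over the finite parts of the $\xi$-cohomological discrete automorphic representations of $\G$ such that $\pi_p$ has semisimple parameter $\phi$. Each $\pi_p$ equals $\pi_\psi$ for a regular $\psi=\psi(\pi_p)$, and there are finite-dimensional vector spaces $M(\pi_f,d)$ with the following properties.
\begin{enumerate}
\item (Eigensheaf decomposition) Equivariantly for the Hecke algebra away from $p$,
\[\F_{\mathrm{IC},\phi}\simeq\bigoplus_{\pi_f}\ \bigoplus_{d\in X^*(S_\psi)}(\pi^p)^{K^p}\otimes M(\pi_f,d)\otimes X_{\psi,d}|_U .\]
\item (Multiplicities) If $(\pi^p)^{K^p}\ne0$, the multiplicity space of $(\pi^p)^{K^p}\otimes\pi_p$ in $\IH^k$ is isomorphic to $\bigoplus_dM(\pi_f,d)\otimes V^k_{-d}$ as a representation of the local Weil group.
\end{enumerate}
\end{theorem}

\begin{remark}
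The theorem applies to every cohomological discrete $\pi$, tempered or not, at a set of primes of positive density. Indeed, the Galois representation attached to $\pi$ has distinct Hodge--Tate weights. By Sen's theorem, the identity component of its monodromy group contains an element with distinct eigenvalues, and Chebotarev's theorem applies.
\end{remark}

\begin{remark}
For $\GL_n$, eigensheaves were constructed by Ansch\"utz--Le Bras \cite{ALB} for irreducible parameters, and by Nguyen \cite{Ngu} and Zou \cite{Zou} for regular parameters with no two constituents of the form $\rho,\rho(1)$. Hamann \cite{Ham} treats generic toral parameters of other groups, and Hamann--Lee \cite{HL} apply this to Shimura varieties. Castro \cite{Cas} has conditional results at all generic parameters. In these works both copies of $\SL_2$ act trivially. In our setting the Harder--Narasimhan strata interact, and $X_{\psi,d}$ is supported on infinitely many of them as soon as one $\SL_2$ acts nontrivially.
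\end{remark}

\subsection{Applications}
Taking stalks in Theorem~\ref{thm:main} gives the following. For Harris--Taylor varieties, Boyer \cite{Boy} made computations of this kind without a regularity hypothesis. For other signatures, the trace formula gives only alternating sums.

\begin{theorem}[Corollary~\ref{cor:igusa}]
Under Assumption~\ref{ass}, the regular part of each intersection cohomology group of each Igusa variety is a semisimple representation of $\G(\A_f^p)\times J_b$. It is given by a closed formula in the spaces $M(\pi_f,d)$. If $\pi_p$ is generic, then $\pi_f$ contributes only to the middle degree.
\end{theorem}

In the other direction, the decomposition over the discrete spectrum of $\G$ that is expected in \cite{CHZ} cannot hold at every parameter.

\begin{proposition}\label{prop:picard}
Let $\G=\mathrm{GU}(2,1)$ for an imaginary quadratic field in which $p$ is inert, and let $\xi$ be trivial. For small $K^p$, the basic stalk of $\FIC$ contains a simple module for the Hecke algebra away from $p$ that comes from no discrete automorphic representation of $\G$.
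\end{proposition}

\subsection{Proof ideas}
At a regular parameter, each Hecke operator is a sum of autoequivalences $L_\lambda$, as in \cite{ALB,Ngu,Zou}. We study a sheaf $A$ through the representations $\Phi_\lambda A=i_1^*L_\lambda A$ of $G(\Q_p)$. Their Jacquet modules detect all stalks and costalks of $A$. On $U$ it is enough to use the weights $\lambda$ of $V$, and for $\FIC$ these representations are summands of intersection cohomology.

Suppose that $\pi_\psi$ is the only constituent of the $\Phi_\lambda A$. Then the stalks and costalks of $A$ satisfy opposite inequalities. This leaves no freedom in gluing $A$ along the strata, which is the source of Theorem~\ref{thm:main}. To construct such sheaves, we apply $L_\lambda$ to $i_{1!}\pi_\psi$ with $\lambda$ deep in a cone. The unwanted constituents then leave any given quasi-compact open set, while an Euler characteristic prevents the result from vanishing. This step is modelled on the role of a high power of the polarization in geometric invariant theory \cite{Tel}.

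It remains to compute the shifts. For Steinberg summands we use a theorem of Dat \cite{Dat} and a globalization in regular weight, a device taken from Hansen \cite{Han}. The Arthur $\SL_2$ then appears when we compare two extensions of one supercuspidal representation across one stratum.

\subsection{Concluding remarks}
We do not prove the whole conjecture of \cite{CHZ}. Non-split primes, type C and non-regular parameters remain open. The last case includes all summands $\rho\boxtimes S_a\boxtimes S_b$ with $a,b>1$. We also express the multiplicities $M(\pi_f,d)$ through intersection cohomology, and do not compare them with Arthur's multiplicity formula. Proposition~\ref{prop:picard} suggests that a general statement should be indexed by global Arthur parameters.

\subsection{Organization of the paper}
In \S\ref{s:prelim} we collect preliminaries. In \S\ref{s:detect} we show that the functors $\Phi_\lambda$ detect stalks. We construct and characterize the eigensheaves in \S\ref{s:construct}, and prove Theorem~\ref{thm:local} in \S\ref{s:degrees}. The global results are proved in \S\ref{s:global}.

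\section*{Notation and conventions}
\begin{itemize}
\item We identify $\Bun_G$ with a product of stacks of vector bundles on the Fargues--Fontaine curves of the fields $E$ \cite[IX.6]{FS}. Our notation is that of a single factor. In general, flags, slopes and degrees are taken factor by factor. Levi subgroups of $G$ are groups of the same form.
\item We write $J_b$ for the $p$-adic group attached to $b\in B(G)$. The functors $i_b^*$ and $i_b^!$ include the twist by $\delta_b^{-1/2}[\langle2\rho_G,\nu_b\rangle]$, where $\delta_b$ is the modulus character. So they preserve parameters \cite[IX.7.2]{FS}, and a sheaf is perverse if its stalks lie in degrees $\le0$ and its costalks in degrees $\ge0$. The sets $\{b: b\le b'\}$ are open.
\item The operator $T_{\std}$ raises degrees by one. When Weil actions are forgotten, we regard representations of the dual group of $\mathrm{Res}_{E/\Q_p}\GL_n$ as representations of the diagonal $\GL_n$.
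\item Let $V$ be a tensor product of minuscule representations. Its weights are all the integral points of their convex hull. We let $U_V\subset\Bun_G$ be the quasi-compact open substack of bundles whose slope vector has its negative in this convex hull. Then $i_1^*T_VA$ depends only on $A|_{U_V}$. For the representation $V$ of a Shimura datum, $U_V=U$. The notation $U_V$ is used only for such tensor products, and sheaves on $U_V$ are extended by zero when necessary.
\item We write $\langle\sigma\rangle$ for the category of bounded complexes of finite length all of whose constituents are isomorphic to the irreducible representation $\sigma$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

Fix a regular parameter $\phi=\bigoplus_{i\in I}\rho_i$ and put $n_i=\dim\rho_i$. Make $I$ into a graph by joining $i$ and $i'$ when $\rho_{i'}\simeq\rho_i(1)$. It is a disjoint union of paths. An \emph{interval} is a nonempty connected subset. For $C\subset I$ and $\lambda\in\Z^I$, put $n(C)=\sum_{i\in C}n_i$ and $\lambda(C)=\sum_{i\in C}\lambda_i$. Let $\bar\lambda\in\Z^{\pi_0(I)}$ be the vector of sums of $\lambda$ over the components.

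\subsection{Representations with regular parameter}
For an ordered partition $C_\bullet=(C_1,\dots,C_t)$ of $I$, let $r_{C_\bullet}$ be the part of the normalized Jacquet functor on which the $k$-th factor has parameter $\bigoplus_{i\in C_k}\rho_i$. By \cite[\S2]{Zel}, the irreducible representations of $G(\Q_p)$ with parameter $\phi$ are the $\pi_o$, indexed by the orientations $o$ of the graph $I$. We say that $C_\bullet$ is \emph{compatible} with $o$ if every arrow between different parts goes from an earlier part to a later one. Then
\begin{equation}\label{eq:zel}
r_{C_\bullet}\pi_o=\begin{cases}\boxtimes_k\,\pi_{o|C_k}&\text{if $C_\bullet$ is compatible with $o$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

An orientation is \emph{linear} if each component is of one of two types. In \emph{Steinberg type} all arrows go from $\rho(1)$ to $\rho$. In \emph{Speh type} all arrows go from $\rho$ to $\rho(1)$. Linear orientations correspond to regular Arthur parameters $\psi$ with semisimple parameter $\phi$, and $\pi_o=\pi_\psi$. We have $X^*(S_\psi)=\Z^{\pi_0(I)}$. The cocharacter $h$ becomes a function $I\to\Z$, which we extend linearly to $\Z^I$. It is zero on a component of Steinberg type. On a component of Speh type with $s$ vertices, it takes the values $s-1,s-3,\dots,1-s$ in the order of the arrows. We fix a linear orientation $o$.

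A \emph{slope function} is a map $\nu:I\to\Q$. Its \emph{pieces} are the maximal intervals on which it is constant. We require that $\deg_\nu C:=\sum_{i\in C}n_i\nu(i)$ be an integer for every piece $C$. The \emph{degree} of $\nu$ is the vector $d(\nu)\in\Z^{\pi_0(I)}$ of degrees of the components. Let $b(\nu)$ be the bundle with slopes $\nu(i)$, each counted $n_i$ times.

We recall some facts about inner forms of $\GL_n$ from \cite{DKV,Tad90}. For an interval $C$ and $d\in\Z$, consider the automorphism group of the semistable bundle of rank $n(C)$ and degree $d$. The generalized Steinberg representation attached to $C$ has a Jacquet--Langlands transfer to this group. The transfer is supercuspidal exactly when $d$ is prime to $|C|$, and all supercuspidals arise in this way. Let $\sigma_{C,d}$ be the transfer in Steinberg type, and its Aubert dual in Speh type. Its supercuspidal Jacquet module is obtained by cutting $C$ into $\gcd(|C|,d)$ equal intervals, listed in the order of the arrows.

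It follows that the category of finite length representations of $J_b$ with parameter $\phi$ is a direct sum of \emph{$\nu$-parts}, one for each slope function with $b(\nu)=b$. In the $\nu$-part, the factor of $J_b$ of slope $x$ has parameter $\bigoplus_{\nu(i)=x}\rho_i$. No edge joins two pieces of the same slope. Hence parabolic induction from the Levi subgroup defined by the pieces is an equivalence onto the $\nu$-part, with inverse the Jacquet functor. Let $\sigma_\nu$ be the irreducible representation induced from $\boxtimes_C\,\sigma_{C,\deg_\nu C}$, where $C$ runs over the pieces.

\begin{lemma}\label{lem:reps}
\leavevmode
\begin{enumerate}
\item Let $\sigma$ be irreducible in the $\nu$-part. Suppose that a Jacquet module of $\sigma$ has a supercuspidal constituent in which the intervals inside each piece occur in the order of the arrows. Then $\sigma\simeq\sigma_\nu$.
\item Every nonzero object generates $\langle\sigma_\nu\rangle$ as a thick subcategory. An object of $\langle\sigma_\nu\rangle$ with endomorphism ring $\Lambda$ and no negative self-extensions is a shift of $\sigma_\nu$.
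\end{enumerate}
\end{lemma}
\begin{proof}
The supercuspidal support of $\sigma$ is determined by $\nu$. By regularity, the representation induced from it has multiplicity-free supercuspidal Jacquet modules. So each ordering of the support occurs in exactly one irreducible representation. The ordering in (1) occurs in $\sigma_\nu$ by the geometric lemma.

With the central character fixed, a discrete series representation has no higher self-extensions \cite{Mey}. By duality \cite{SS}, the same holds for its Aubert dual. Let $t$ be the number of pieces. Twisting by unipotent unramified representations of the Levi subgroup therefore identifies $\langle\sigma_\nu\rangle$ with the category of bounded complexes of $\Lambda[[y_1,\dots,y_t]]$-modules with finite length cohomology. The first assertion of (2) is now the Hopkins--Neeman theorem \cite{Nee}. For the second, there is a nonzero map from the top cohomology to the bottom cohomology, so the object lies in one degree. A finite length module with endomorphism ring $\Lambda$ is simple.
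\end{proof}

\subsection{The spectral action}
Let $D_\phi$ be the category of ULA sheaves on $\Bun_G$ whose stalks have parameter $\phi$. Every ULA sheaf is the direct sum of its components in such categories \cite[Appendix~A]{HL}. For the groups $J_b$, Fargues--Scholze parameters are the semisimplified classical ones \cite[Theorem~1.0.3]{HKW}. So stalks and costalks of objects of $D_\phi$ are bounded complexes of finite length.

The centralizer of $\phi$ is $S=\mathbb G_m^I$. The completion of the spectral Bernstein centre at $\phi$ is $R=\Lambda[[x_i:i\in I]]$. By Grothendieck's monodromy theorem, the base change to $R$ of the stack of parameters is
\begin{equation}\label{eq:par}
\Big[\mathrm{Spec}\,R[N_\alpha]/\big((x_i-x_{i'})N_\alpha\big)\ \big/\ S\Big],
\end{equation}
with one variable $N_\alpha$ for each edge $\alpha=\{i,i'\}$. The universal Weil--Deligne representation is $\bigoplus\rho_i\otimes\mathrm{unr}(1+x_i)$ with monodromy $\sum N_\alpha$. On $D_\phi$, the spectral action \cite[X.1]{FS} factors through \eqref{eq:par}. So the line bundle given by $\lambda\in X^*(S)=\Z^I$ acts by an autoequivalence $L_\lambda$ of $D_\phi$, and
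\begin{equation}\label{eq:hecke}
L_\lambda L_{\lambda'}\simeq L_{\lambda+\lambda'},\qquad T_V\simeq\bigoplus_\lambda V(\lambda)\otimes L_\lambda .
\end{equation}
Here $V(\lambda)$ is the weight space for $S$. We put $\Phi_\lambda=i_1^*L_\lambda$, and write $\lambda\in V$ when $V(\lambda)\neq0$. For $\lambda\in V$, the complex $\Phi_\lambda A$ depends only on $A|_{U_V}$.

\subsection{Constant terms}
An ordered partition $C_\bullet$ defines a parabolic $P$ with Levi quotient $M$. The stack $\Bun_P$ classifies flags with successive quotients of ranks $n(C_1),\dots,n(C_t)$, the first being a subbundle. We use the normalized constant term functors of \cite{HHS}. By Theorem~1.2.1 there, $\CT_{P!}$ is isomorphic to $\CT_{P^-*}$ and preserves ULA sheaves. Let $\CT_{C_\bullet}A$ be the component of $\CT_{P!}A$ on which the $k$-th factor has parameter $\bigoplus_{i\in C_k}\rho_i$.

\begin{lemma}\label{lem:ct}
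\leavevmode
\begin{enumerate}
\item Let $c$ be a basic point of $\Bun_M$ with image $b$ in $\Bun_G$. If its $t$ slopes are weakly decreasing, then $i_c^*\CT_{C_\bullet}\simeq r_{C_\bullet}i_b^*$. If they are weakly increasing, then $i_c^*\CT_{C_\bullet}\simeq r_{C_\bullet}i_b^!$. Here $r_{C_\bullet}$ is the Jacquet functor for $J_b$.
\item The sheaf $\CT_{C_\bullet}i_{1!}\pi$ vanishes where the first factor has positive degree. On the component where all factors have degree $0$, it is $i_{1!}r_{C_\bullet}\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By transitivity of constant terms, we may assume in (1) that the slopes are constant or strictly monotone. If they are constant, the part of $\Bun_P$ over $c$ is the classifying stack of a parabolic subgroup of $J_b$. If they are strictly decreasing, it is the stratum of $b$. If they are strictly increasing, the same is true for $P^-$, and we use $\CT_{P!}\simeq\CT_{P^-*}$ and the openness of $c$. Part (2) follows from the semistability of the trivial bundle.
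\end{proof}

The next proof uses the standard filtration of a Hecke operator by semi-infinite orbits, as in \cite{BG,Ham}. Regularity makes it split.

\begin{proposition}\label{prop:leibniz}
On $D_\phi$ we have $\CT_{C_\bullet}L_\lambda\simeq L_\lambda\CT_{C_\bullet}$. In particular,
\begin{equation}\label{eq:key}
r_{C_\bullet}\Phi_\lambda\simeq\Phi_\lambda\CT_{C_\bullet}.
\end{equation}
\end{proposition}
\begin{proof}
We claim that $\CT_{P!}T_{\std}$ has a $W_E$-equivariant filtration with graded pieces $T_{\std_k}\CT_{P!}$, where $\std_k$ is the standard representation of the $k$-th factor of $\widehat M$. By transitivity we may take $P$ maximal, of type $(m_1,m_2)$.

Let $Y$ classify a subbundle $\E_1\subset\E$ of rank $m_1$ together with a modification $\E'\subset\E$ of length one. It is the union of the open locus $Y_1$ where $\E_1\not\subset\E'$ and its closed complement $Y_2$. On $Y_k$, the flag $\E_1\cap\E'\subset\E'$ is a point of $\Bun_P$, and the associated graded bundles differ by a modification of the $k$-th factor. So $Y_k$ maps to the fibre product over $\Bun_M$ of $\Bun_P$ and the Hecke stack for $\std_k$. For $k=1$ this map is an isomorphism, since $\E$ is a pushout. For $k=2$ it is a torsor under the vector group $\mathrm{Ext}^1(\E/\E',\E_1)$ of rank $m_1$.

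Write $\{j\}=[j](j/2)$. The kernel of $T_{\std}$ is $\Lambda\{m_1+m_2-1\}$, and the vector group contributes $\{-2m_1\}$. The normalizing sheaf $\delta_P^{1/2}[\dim\Bun_P]$ at $\E$ differs from the one at $\E'$ by $\{-m_2\}$ on $Y_1$, and by $\{m_1\}$ on $Y_2$. In both cases the total is $\{m_k-1\}$, the normalization of $T_{\std_k}$. The claim follows by base change and excision.

Choose $\tau\in\Lambda[W_E]$ acting as a projector of rank one on $\rho_i$ and as zero on the other $\rho_{i'}$. On $D_\phi$, inverting $\tau$ in $T_{\std}$ gives $L_{e_i}$, where $e_i$ is the $i$-th basis vector. On the component defined by $C_\bullet$, inverting $\tau$ in $T_{\std_k}$ gives $L_{e_i}$ if $i\in C_k$, and zero otherwise. This proves the proposition for $\lambda=e_i$, and hence for all $\lambda$. Finally, \eqref{eq:key} follows from Lemma~\ref{lem:ct}(1).
\end{proof}

\subsection{Global input}\label{ss:input}
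Under Assumption~\ref{ass}, we use the following facts.
\begin{enumerate}
\item[(G1)] The sheaf $\FIC$ is perverse and ULA on $U$, and the Hecke algebra $\mathcal H$ away from $p$ acts on it. Equivariantly for all actions, $i_1^*T_V\FIC$ computes $\IH^*$. The complex $\delta_b^{1/2}\otimes i_b^*\FIC$ computes the intersection cohomology of the partially minimally compactified Igusa variety $\mathrm{Ig}^{b,*}$ \cite[Theorem~1.2, Remark~1.3]{CHZ}.
\item[(G2)] Each $\IH^k$ is a direct sum of modules $(\pi^p)^{K^p}\otimes\pi_p$ with $\pi$ discrete and $\xi$-cohomological. This follows from \cite{BC} and Zucker's conjecture; see \cite[\S7.5]{CHZ}. If $\xi$ has regular highest weight, then $\IH^k=0$ for $k\ne0$ \cite{VZ}.
\item[(G3)] Such a $\pi$ has a base change to $\GL_1\times\GL_n$ whose second factor is an isobaric sum of conjugate self-dual discrete representations. The base change is compatible with $\pi$ at $p$, at almost all other primes, and on infinitesimal characters \cite{Shin}.
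\item[(G4)] For basic $b$, the stalk $i_b^*\FIC$ lies in degree $0$. It is a finite sum of copies of the space of automorphic forms of weight $\xi$ and tame level $K^p$ on an inner form $\G'$. This form is compact modulo centre at infinity, equals $J_b$ at $p$, and equals $\G$ at the other primes \cite[Theorem~6.30]{RZ}.
\end{enumerate}

\begin{lemma}\label{lem:global}
Let $\pi$ be as in \textup{(G2)}. Then $\pi_p$ is determined by the Hecke eigenvalues of $\pi$ at almost all primes. If its parameter is regular, then $\pi_p=\pi_o$ for a linear orientation $o$. If in addition $\xi$ is regular, every component is of Steinberg type.
\end{lemma}
\begin{proof}
The first assertion follows from (G3) and strong multiplicity one for isobaric representations. The $\GL_n$-components of $\pi_p$ are unitary. By \cite{Tad86}, they are products of Speh representations, attached to unitary parameters $\rho\boxtimes S_a\boxtimes S_b$ and twisted by $|\det|^x$ with $|x|<1/2$. Regularity forces $a=1$ or $b=1$. Two disjoint adjacent intervals have centres at distance at least $1$, so no edge joins two of these factors. Thus $o$ is linear.

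If $\xi$ is regular, no two entries of the infinitesimal character differ by $1$. So the discrete representations in (G3) are cuspidal, and $\pi_p$ is generic.
\end{proof}

\section{Detecting sheaves with Hecke operators}\label{s:detect}

We begin with a non-vanishing statement.

\begin{lemma}\label{lem:euler}
Suppose that the vertices belonging to each factor of $G$ form one interval. Let $b$ be basic, and let $\sigma$ be the exterior product of the corresponding representations $\sigma_{C,d}$. For every $\lambda$, the sheaf $L_\lambda i_{b!}\sigma$ has a nonzero stalk at a basic point.
\end{lemma}
\begin{proof}
Let $Z$ be the central subgroup generated by a uniformizer in each factor. After an unramified twist, $Z$ acts trivially on $\sigma$. Our functors are $\Lambda[Z]$-linear, so we may work in the base change of our categories along $\Lambda[Z]\to\Lambda$. This replaces each group $J_c$ by $J_c/Z$.

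Put $A=L_\lambda i_{b!}\sigma$. As recalled in the proof of Lemma~\ref{lem:reps}, we have $\RHom_{J_b/Z}(\sigma,\sigma)=\Lambda$. Since $L_\lambda$ is an equivalence, $\RHom(A,A)=\Lambda$. The support of $A$ is finite, so excision gives
\[1=\sum_c\chi\big(\RHom_{J_c/Z}(i_c^*A,i_c^!A)\big).\]
If $c$ is not basic, the centre of $J_c/Z$ is not compact. Let $H$ be the subgroup generated by the compact subgroups of $J_c/Z$. The complex in the $c$-th term is the cohomology of the nonzero lattice $(J_c/Z)/H$ with coefficients in the finite-dimensional complex $\RHom_H(i_c^*A,i_c^!A)$. Its Euler characteristic is therefore zero. So the basic term is nonzero.
\end{proof}

\begin{proposition}\label{prop:detect}
Let $A\in D_\phi$.
\begin{enumerate}
\item If $\Phi_\lambda A=0$ for all $\lambda\in V$, then $A|_{U_V}=0$.
\item Suppose that $\CT_{C_\bullet}A$ has a nonzero stalk at a basic point $c$ whose image lies in $U_V$. Let $d_1,\dots,d_t$ be the degrees of $c$. Then there is $\lambda\in V$ with $\lambda(C_k)=-d_k$ for all $k$ and $r_{C_\bullet}\Phi_\lambda A\ne0$.
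\end{enumerate}
\end{proposition}
\begin{proof}
We first deduce (2) from (1) for the Levi subgroup $M$. Let $V_M$ be the minuscule representation of $\widehat M$ whose weights have sum $-d_k$ on the $k$-th block. Let $v$ be the negative of the slope vector of $c$. Any weight $w\in\Z^n$ of $V_M$ has $w_j\in\{\lfloor v_j\rfloor,\lceil v_j\rceil\}$, and has the same block sums as $v$. Let $\mu'$ be the highest weight of $V$. For every integer $m$ we get
\[\sum_j\max(w_j-m,0)=\sum_j\max(v_j-m,0)\le\sum_j\max(\mu'_j-m,0).\]
For integral vectors with equal sums, these inequalities say that $w$ lies in the convex hull of the Weyl orbit of $\mu'$. So every weight of $V_M$ is a weight of $V$. Since $c\in U_{V_M}$, part (1) for $M$ gives $\lambda\in V_M$ with $\Phi_\lambda\CT_{C_\bullet}A\ne0$. Now apply \eqref{eq:key}.

We prove (1) by induction on the semisimple rank, so we may use (2) for proper Levi subgroups. By Lemma~\ref{lem:ct}(1), the stalks of $A$ at non-basic points of $U_V$ vanish. For the same reason, the stalk at the basic point $b$ has no nonzero proper Jacquet modules. If it is nonzero, it lies in $\langle\sigma\rangle$ for a supercuspidal $\sigma$ as in Lemma~\ref{lem:euler}. Take $\lambda\in V$. The kernel of $\Phi_\lambda i_{b!}$ is thick and contains $i_b^*A$, so it contains $\sigma$ by Lemma~\ref{lem:reps}(2). This contradicts Lemma~\ref{lem:euler}, because $L_\lambda i_{b!}\sigma$ lives on the component of degree $0$.
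\end{proof}

\section{Construction of the eigensheaves}\label{s:construct}

We keep the linear orientation $o$ and put $\pi=\pi_o$. For $d\in\Z^{\pi_0(I)}$, let $\nu_d$ be the slope function of degree $d$ that is constant on each component. Put $b_d=b(\nu_d)$ and $\sigma_d=\sigma_{\nu_d}$. Thus $b_0=1$ and $\sigma_0=\pi$.

\subsection{Sheaves of a given type}

\begin{definition}
A ULA sheaf $A$ on $U_V$ with parameter $\phi$ has \emph{type $o$} if $\Phi_\lambda A\in\langle\pi\rangle$ for all $\lambda\in V$. It has \emph{type $(o,d)$} if in addition $\Phi_\lambda A=0$ for all $\lambda\in V$ with $\bar\lambda\ne-d$. We write $\mathcal C_d\subset D_\phi$ for the category of sheaves on $\Bun_G$ that satisfy both conditions for all $\lambda\in\Z^I$.
\end{definition}

These conditions define thick subcategories, and $L_\lambda$ is an equivalence $\mathcal C_d\to\mathcal C_{d+\bar\lambda}$.

\begin{lemma}\label{lem:monotone}
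Let $A$ have type $o$ on $U_V$, and let $\nu$ be a slope function with $b=b(\nu)\in U_V$.
\begin{enumerate}
\item If $(i_b^*A)_\nu\ne0$, then $\nu$ weakly decreases along the arrows. If $(i_b^!A)_\nu\ne0$, then $\nu$ weakly increases along the arrows.
\item If $\nu=\nu_d$, then $(i_b^*A)_\nu$ and $(i_b^!A)_\nu$ lie in $\langle\sigma_d\rangle$.
\item If $A$ has type $(o,d)$, then both complexes vanish unless $d(\nu)=d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma$ be a constituent of one of the two complexes. Choose a supercuspidal constituent of a Jacquet module of $\sigma$. It defines a partition $C_\bullet$ of $I$ into intervals on which $\nu$ is constant, ordered within each slope. Order the slopes decreasingly for a stalk, and increasingly for a costalk. By Lemma~\ref{lem:ct}(1) and exactness of Jacquet functors, Proposition~\ref{prop:detect}(2) applies. It gives $\lambda\in V$ with $\bar\lambda=-d(\nu)$ and $r_{C_\bullet}\Phi_\lambda A\ne0$. This proves (3). By \eqref{eq:zel}, the partition $C_\bullet$ is compatible with $o$. This proves (1), and (2) follows from Lemma~\ref{lem:reps}(1).
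\end{proof}

If $d(\nu)=d$, then $\nu_d$ is obtained from $\nu$ by averaging. So $b(\nu)\ge b_d$, with equality only for $\nu=\nu_d$. A sheaf $A$ of type $(o,d)$ is therefore supported on $\{b\ge b_d\}$, and
\[i_{b_d}^!A=i_{b_d}^*A\in\langle\sigma_d\rangle .\]

\begin{proposition}\label{prop:hom}
Let $A$ have type $(o,d)$ and $B$ have type $o$ on $U_V$, where $b_d\in U_V$. Then
\[\RHom(A,B)\xrightarrow{\ \sim\ }\RHom(i_{b_d}^*A,i_{b_d}^!B).\]
In particular, $i_{b_d}^*$ is fully faithful on sheaves of type $(o,d)$, and on $\mathcal C_d$. Sheaves of types $(o,d)$ and $(o,d')$ are orthogonal for $d\ne d'$.
\end{proposition}
\begin{proof}
By excision, $\RHom(A,B)$ has a finite filtration with graded pieces $\RHom((i_b^*A)_\nu,(i_b^!B)_\nu)$. By Lemma~\ref{lem:monotone}(1), such a piece vanishes unless $\nu$ is constant on components. By part (3), this leaves only $\nu=\nu_d$. For $\mathcal C_d$, pass to the limit over an exhaustion by open substacks $U_V$.
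\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop:exist}
For every $d$, the functor $i_{b_d}^*:\mathcal C_d\to\langle\sigma_d\rangle$ is an equivalence.
\end{proposition}
\begin{proof}
The functor is fully faithful, so its essential image is thick. By Lemma~\ref{lem:reps}(2) it suffices to show that $\mathcal C_d\ne0$. Using the equivalences $L_\lambda$, we may assume $d=0$.

Put $H_\lambda=\Phi_\lambda i_{1!}\pi$. It vanishes unless $\lambda(I)=0$. For a nonempty proper subset $C\subset I$, formula \eqref{eq:key} and Lemma~\ref{lem:ct}(2) give
\begin{equation}\label{eq:ss}
r_{(C,I\smallsetminus C)}H_\lambda=0\quad\text{if }\lambda(C)<0 .
\end{equation}
For an arrow $\alpha$, let $I_\alpha$ consist of its head and all later vertices of its component. We make three observations.

(a) \emph{If $\bar\lambda\ne0$, then $H_\lambda=0$.} We may assume $\lambda(I)=0$, so some component $C$ has $\lambda(C)<0$. By \eqref{eq:zel}, the functor $r_{(C,I\smallsetminus C)}$ kills no irreducible representation. Now apply \eqref{eq:ss}.

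(b) \emph{If $\lambda(I_\alpha)<0$ for all $\alpha$, then $H_\lambda\in\langle\pi\rangle$.} The only edge between $I_\alpha$ and its complement is $\alpha$. So if $o'$ reverses $\alpha$, then $r_{(I_\alpha,I\smallsetminus I_\alpha)}\pi_{o'}\ne0$. By \eqref{eq:ss}, $\pi_{o'}$ does not occur in $H_\lambda$.

(c) \emph{If $\bar\lambda=0$, then $H_\lambda\ne0$.} Let $C_\bullet$ be the partition into components. By \eqref{eq:key} and Lemma~\ref{lem:ct}(2), we have $r_{C_\bullet}H_\lambda=\Phi_\lambda i_{1!}r_{C_\bullet}\pi$. This is nonzero by Lemma~\ref{lem:euler}.

Now let $V_m=(\std\otimes\std^\vee)^{\otimes m}$. The functionals $\lambda\mapsto\lambda(I_\alpha)$ and the coordinates of $\bar\lambda$ are linearly independent. So there is $\kappa\in\Z^I$ with $\bar\kappa=0$ and $(\lambda+\kappa)(I_\alpha)<0$ for all $\alpha$ and all $\lambda\in V_m$. By (a) and (b), the restriction of $L_\kappa i_{1!}\pi$ to $U_{V_m}$ has type $(o,0)$. By (c), its stalk at $1$ is nonzero.

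By Proposition~\ref{prop:hom} and Lemma~\ref{lem:reps}(2), there is therefore a sheaf of type $(o,0)$ on $U_{V_m}$ with stalk $\pi$ at $1$, unique up to unique isomorphism. As $m$ grows, these sheaves glue to a sheaf on the component of degree $0$. Every $\lambda$ with $\lambda(I)=0$ lies in some $V_m$, so this sheaf is a nonzero object of $\mathcal C_0$.
\end{proof}

\begin{definition}
Let $X_d=X_{\psi,d}$ be the object of $\mathcal C_d$ with $i_{b_d}^*X_d=\sigma_d$.
\end{definition}

It has endomorphism ring $\Lambda$ and no negative self-extensions. These properties are preserved by $L_\lambda$. So by Lemma~\ref{lem:reps}(2) there are integers $\varepsilon(\lambda)$ with
\begin{equation}\label{eq:eps}
L_\lambda X_0\simeq X_{\bar\lambda}[-\varepsilon(\lambda)].
\end{equation}
If $\bar\lambda=-d$, then $\Phi_\lambda$ is an equivalence
\begin{equation}\label{eq:equiv}
\langle\sigma_d\rangle\simeq\mathcal C_d\xrightarrow{\ \sim\ }\langle\pi\rangle,\qquad X_d\mapsto\pi[\varepsilon(-\lambda)].
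\end{equation}
It sends the simple object to a shift of the simple object. Hence it is $t$-exact up to that shift.

\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
Every sheaf $A$ of type $o$ on $U_V$ is isomorphic to $\bigoplus_dA_d|_{U_V}$ with $A_d\in\mathcal C_d$. The sum is over the finitely many $d$ with $b_d\in U_V$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:hom}, restriction embeds these categories $\mathcal C_d$ as mutually orthogonal full triangulated subcategories. So it suffices to show that $A$ is an iterated extension of such restrictions. We induct on the size of the set $\Sigma$ of points of $U_V$ that are $\ge$ some point of the support of $A$.

Let $b$ be minimal in $\Sigma$. Then $i_b^!A=i_b^*A$. By Lemma~\ref{lem:monotone}, this complex is a sum of objects $M_d\in\langle\sigma_d\rangle$ with $b_d=b$. Let $B$ be the sum of the corresponding objects of the $\mathcal C_d$, restricted to $U_V$. By Proposition~\ref{prop:hom}, there is a map $B\to A$ that is an isomorphism at $b$. Its cone has type $o$ and is supported on $\Sigma\smallsetminus\{b\}$.
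\end{proof}

\section{Cohomological degrees and perversity}\label{s:degrees}

For an interval $C$ with the orientation induced by $o$, write $X_{C,d}$, $\varepsilon_C$ and $h_C$ for the objects attached to $\GL_{n(C)}$. We evaluate $\varepsilon_C$ and $h_C$ on $\lambda\in\Z^I$ by restriction.

\subsection{Stalks}

\begin{lemma}\label{lem:stalk}
Let $\nu$ be a slope function of degree $d$, and put $b=b(\nu)$. Let $C_1,\dots,C_t$ be a partition of $I$ into intervals on which $\nu$ is constant. Let $\lambda\in\Z^I$ satisfy $\lambda(C_k)=\deg_\nu C_k$ for all $k$. If $\nu$ weakly decreases along the arrows, then $(i_b^*X_d)_\nu$ is $\sigma_\nu$, placed in degree
\begin{equation}\label{eq:degree}
\sum_k\varepsilon_{C_k}(\lambda)-\varepsilon(\lambda).
\end{equation}
If $\nu$ weakly increases along the arrows, the same holds for $(i_b^!X_d)_\nu$.
\end{lemma}
\begin{proof}
Order the $C_k$ compatibly with $o$, so that their slopes decrease weakly in the first case and increase weakly in the second. Restrict $\CT_{C_\bullet}X_0$ to the component where all degrees are zero. By \eqref{eq:key} and \eqref{eq:zel}, the result lies in the category $\mathcal C_0$ for $M$ and has neutral stalk $\boxtimes_k\pi_{o|C_k}$. So it is $\boxtimes_kX_{C_k,0}$.

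Apply $L_\lambda$, and use Proposition~\ref{prop:leibniz} and \eqref{eq:eps}. At the basic point with degrees $\lambda(C_k)$, the stalk of $\CT_{C_\bullet}X_d$ is then $\boxtimes_k\sigma_{C_k,\lambda(C_k)}$, placed in degree \eqref{eq:degree}. By Lemma~\ref{lem:ct}(1), this is a Jacquet module of the complex in question. Taking the $C_k$ to be the pieces of $\nu$ shows that the complex is a shift of $\sigma_\nu$. Any choice of the $C_k$ then computes the shift.
\end{proof}

For $\nu=\nu_d$ the degree is zero by definition. Hence
\begin{equation}\label{eq:add}
\varepsilon(\lambda)=\sum_k\varepsilon_{C_k}(\lambda)\quad\text{if }\lambda(C_k)=\deg_{\nu_d}C_k\text{ for all }k .
\end{equation}

\subsection{The shifts}

\begin{proposition}\label{prop:shift}
We have $\varepsilon=h$. For each edge $\alpha$ of Steinberg type, $N_\alpha$ acts invertibly on every $X_d$.
\end{proposition}
\begin{proof}
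We reduce to the case where $I$ is one interval. For the first assertion, use \eqref{eq:add} with the partition $C_\bullet$ into components. For the second, note that $N_\alpha$ is a map between sheaves $L_\lambda X_d$. Once $\varepsilon=h$ is known, its source and target are isomorphic and have endomorphism ring $\Lambda$. So it suffices to show that $N_\alpha$ is nonzero on $T_{\std}X_0$. This can be checked after applying $\CT_{C_\bullet}$, by the $W_E$-equivariant filtration in the proof of Proposition~\ref{prop:leibniz}.

So let $I$ have $s$ vertices. We induct on $s$. Put $f=\varepsilon-h$ and $K=\{\kappa:\kappa(I)=0\}$. By \eqref{eq:eps}, we have $f(\lambda+\kappa)=f(\lambda)+f(\kappa)$ for $\kappa\in K$. Let $C_1$ consist of the first $s_1$ vertices in the order of the arrows, and $C_2$ of the last $s_2=s-s_1$, where $0<s_1<s$. In Speh type,
\begin{equation}\label{eq:h}
h_{C_1}(\lambda)+h_{C_2}(\lambda)-h(\lambda)=s_1\lambda(C_2)-s_2\lambda(C_1).
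\end{equation}
In Steinberg type the left side is zero. So by \eqref{eq:add} and induction, $f(\lambda)=0$ whenever $s_1\lambda(C_2)=s_2\lambda(C_1)$. Such $\lambda$ exist in every total degree not prime to $s$. If $s\ge3$, those of total degree $0$ generate $K$. It remains to prove:
\begin{enumerate}
\item[(i)] for each $d$ prime to $s$, there is $\lambda$ with $\lambda(I)=d$ and $f(\lambda)=0$;
\item[(ii)] if $s=2$, then $f$ vanishes on $K$.
\end{enumerate}

\emph{Step 1: Steinberg type, (ii) and monodromy.} Every subsheaf of colength one in $\mathcal O(1/n)$ is a trivial bundle. So the stalk of $T_{\std}X_0$ at $\mathcal O(1/n)$ is the derived $\pi$-isotypic part of the cohomology of the Lubin--Tate tower \cite[IX.3, IX.7.4]{FS}. Dat's theorem \cite[Th\'eor\`eme~A]{Dat} computes its total cohomology. Up to twist and duality, it is the tensor product of the Jacquet--Langlands transfer of $\pi$ and the $L$-parameter of $\pi$, including monodromy. This parameter is indecomposable. So the stalk lies in a single degree, and every $N_\alpha$ is nonzero on it. By \eqref{eq:hecke}, the integer $\varepsilon(e_i)$ is independent of $i$. Hence $f$ vanishes on $K$, for every $s$.

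\emph{Step 2: Steinberg type, (i).} The operator $T_{\det}$ comes from the automorphism $\E\mapsto\E(1)$ and introduces no shift. So only the class of $d$ modulo $n$ matters, and we may assume $n\nmid d$.

Choose a totally real field with exactly two places above $p$, both with completion $E$. Choose $F$ and $\G$ as in Assumption~\ref{ass} over this field, with the hermitian space definite at all real places but one. At the remaining place, choose the signature so that the basic point $b$ of $U$ has degree congruent to $d$ in the first factor $\GL_n$. The cocharacter $\mu$ is central in the other factors, and the Shimura variety is compact. Take $\xi$ regular.

The representation $\sigma_{I,d}$ is supercuspidal. Complete it to a supercuspidal representation of $J_b$. By (G4) and the usual Poincar\'e series argument, an unramified twist of it occurs in $i_b^*\FIC$ for small $K^p$. Unramified twists do not change $\varepsilon$, so we ignore the twist. Let $\phi'$ be its parameter, which is regular. Let $A$ be a generalized eigenspace of the spherical Hecke operators in $\F_{\mathrm{IC},\phi'}$ with $i_b^*A\ne0$.

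By (G1), (G2) and Lemma~\ref{lem:global}, the sheaf $A$ has the type given by the Steinberg orientation. Each factor has only one component, so Proposition~\ref{prop:rigid} shows that $A$ comes from a single category $\mathcal C_{d'}$, with $b_{d'}=b$. Now $i_b^*A$ lies in degree $0$ by (G4), and $\Phi_\lambda A$ lies in degree $0$ for $\lambda\in V$ by (G2). By \eqref{eq:equiv}, we get $\varepsilon(-\lambda)=0$. The other factors contribute no shift, so (i) follows.

\emph{Step 3: Speh type.} For $s=1$ the two types agree, so let $s\ge2$. Let $d$ be prime to $s$, and write
\[(s,d)=(s_1,d_1)+(s_2,d_2),\qquad s_1,s_2>0,\qquad s_2d_1-s_1d_2=1 .\]
Put $m=n/s$. Let $b'$ be the sum of the semistable bundles of ranks $ms_1,ms_2$ and degrees $d_1,d_2$. If a stratum carries a representation with parameter $\phi$, the vertices of its polygon lie in $m\Z\times\Z$. The triangle between the polygons of $b_d$ and $b'$ contains no points of this lattice besides its vertices. So $b_d$ and $b'$ are the only such strata in $\{b\le b'\}$.

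Let $X_d'$ be the sheaf for the opposite orientation, which has Steinberg type. As $\sigma_d$ is supercuspidal, $X_d$ and $X_d'$ have the same restriction to $\{b<b'\}$. Therefore the maps
\[i_{b'}^!X_d\to i_{b'}^*X_d\qquad\text{and}\qquad i_{b'}^!X'_d\to i_{b'}^*X'_d\]
have isomorphic cones.

Let $\nu$ be the slope function for $b'$ that gives the larger slope to the first $s_1$ vertices. It decreases along the arrows of $o$ and increases along the opposite arrows. By Lemma~\ref{lem:monotone}(1), comparing the $\nu$-parts of the cones gives
\[(i_{b'}^*X_d)_\nu\simeq(i_{b'}^!X'_d)_\nu[1].\]
The right side lies in degree $-1$, by Lemma~\ref{lem:stalk} and Steps 1 and 2. Let $\lambda$ have sum $d_1$ on the first $s_1$ vertices and sum $d_2$ on the others. By Lemma~\ref{lem:stalk}, induction and \eqref{eq:h}, the left side lies in degree $-1-f(\lambda)$. So $f(\lambda)=0$, which is (i).

Now let $\nu'$ give the larger slope to the last $s_1$ vertices. In the same way,
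\[(i_{b'}^!X_d)_{\nu'}[1]\simeq(i_{b'}^*X'_d)_{\nu'} ,\]
so this costalk of $X_d$ lies in degree $1$. Let $\lambda'$ have sum $d_2$ on the first $s_2$ vertices and sum $d_1$ on the others. Then the costalk also lies in degree $1-f(\lambda')$, so $f(\lambda')=0$. For $s=2$ the difference $\lambda-\lambda'$ generates $K$, which gives (ii).
\end{proof}

For a slope function $\nu$, put $\langle\nu,h\rangle=\sum_in_i\nu(i)h(i)$.

\begin{corollary}\label{cor:stalks}
For every $b\in B(G)$,
\[i_b^*X_d\simeq\bigoplus_\nu\sigma_\nu[\langle\nu,h\rangle].\]
The sum is over the slope functions of degree $d$ with $b(\nu)=b$ that weakly decrease along the arrows. The same formula holds for $i_b^!X_d$, with the sum over those that weakly increase. In particular, $X_d$ is perverse.
\end{corollary}
\begin{proof}
The other $\nu$-parts vanish by Lemma~\ref{lem:monotone}. On an interval $C$, the function $h-h_C$ is constant, equal to the mean of $h$ on $C$. So by Proposition~\ref{prop:shift}, the degree \eqref{eq:degree} equals $-\langle\nu,h\rangle$.

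On each component, $n_i$ is constant, while $h$ has sum zero and weakly decreases along the arrows. By Chebyshev's sum inequality, $\langle\nu,h\rangle\ge0$ for the terms of the stalk and $\langle\nu,h\rangle\le0$ for those of the costalk.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For each $b$ there are finitely many slope functions with $b(\nu)=b$, and for $b=1$ there is only $\nu=0$. So Corollary~\ref{cor:stalks} shows that $\F_\psi$ is ULA, and gives (1) and (3). By \eqref{eq:eps} and Proposition~\ref{prop:shift},
\[L_\lambda X_d\simeq X_{d+\bar\lambda}[-h(\lambda)].\]
Together with \eqref{eq:hecke}, this gives the isomorphism in (2).

The $N_\alpha$ of Steinberg type act invertibly, commute, and have linearly independent $S$-weights. So for fixed $d$ we may choose the displayed isomorphisms so that these $N_\alpha$ become the identity. The Weil group acts on $T_VX_d$ through the universal parameter on \eqref{eq:par}. The $x_i$ act by zero, since $\mathrm{End}(X_d)=\Lambda$. Every $N_\alpha$ of Speh type lowers $h$ by $2$, so these variables do not enter the action on a fixed perverse cohomology sheaf. That action is therefore given by the point with $x_i=0$, with $N_\alpha=1$ in Steinberg type, and with $N_\alpha=0$ in Speh type. This is the $L$-parameter of $\pi_\psi$.
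\end{proof}

\section{Applications}\label{s:global}

\subsection{The decomposition of $\FIC$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algebra $\mathrm{End}(\F_{\mathrm{IC},\phi})$ is finite dimensional. The spherical Hecke operators at almost all primes are central in $\mathcal H$, so they split $\F_{\mathrm{IC},\phi}$ into $\mathcal H$-stable generalized eigenspaces. Let $A\ne0$ be one of them. By Proposition~\ref{prop:detect}(1), we have $i_1^*T_VA\ne0$. By (G1), (G2) and Lemma~\ref{lem:global}, each of its cohomology groups is a direct sum of copies of one representation $\pi_o=\pi_\psi$, with $o$ linear. So $A$ has type $o$, and Proposition~\ref{prop:rigid} gives $A=\bigoplus_dA_d|_U$.

Since $A$ is perverse and $i_{b_d}^!A_d=i_{b_d}^*A_d$, this stalk lies in degree $0$. If $A_d\neq0$, Proposition~\ref{prop:detect}(1) gives $\lambda\in V$ with $\bar\lambda=-d$. The complex $\Phi_\lambda A_d$ is a summand of $i_1^*T_VA$, so its cohomology is semisimple. By the equivalence \eqref{eq:equiv}, the representation $i_{b_d}^*A_d$ is semisimple as well. Therefore
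\[A\simeq\bigoplus_dM_d\otimes X_d|_U\]
for finite-dimensional vector spaces $M_d$.

By Proposition~\ref{prop:hom}, we have $\mathrm{End}(A)=\prod_d\mathrm{End}(M_d)$. So $\mathcal H$ acts on $A$ through actions on the $M_d$. Theorem~\ref{thm:local} now gives
\[H^k(i_1^*T_VA)\simeq\bigoplus_dM_d\otimes\pi_\psi\otimes V^k_{-d},\]
equivariantly for $\mathcal H$, for $G(\Q_p)$ and for the Weil group. As we saw, each nonzero $M_d$ appears on the right for some $k$. By (G2), it is then a direct sum of modules $(\pi^p)^{K^p}$, with $\pi$ discrete, $\xi$-cohomological and $\pi_p=\pi_\psi$. Let $M(\pi_f,d)$ be the multiplicity space of $(\pi^p)^{K^p}$ in $M_d$. Both assertions follow.
\end{proof}

\begin{remark}
The first two paragraphs apply to any perverse ULA sheaf with parameter $\phi$ whose Hecke translates have as neutral stalks sums of shifts of $\pi_\psi$. On every $U_V$, such a sheaf is a direct sum of the $X_{\psi,d}$. So any other construction of perverse sheared eigensheaves with neutral stalk $\pi_\psi$ produces the same summands.
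\end{remark}

\subsection{Igusa varieties}
We normalize intersection cohomology so that the middle degree is $0$.

\begin{corollary}\label{cor:igusa}
Under Assumption~\ref{ass}, let $\phi$ be regular and $b\in B(G,\mu^{-1})$. As modules for $\mathcal H$ and $J_b$,
\[\big(\delta_b^{-1/2}\otimes\IH^k(\mathrm{Ig}^{b,*},\xi)\big)_\phi\simeq\bigoplus_{\pi_f}\bigoplus_\nu(\pi^p)^{K^p}\otimes M(\pi_f,d(\nu))\otimes\sigma_\nu .\]
Here $\nu$ runs over the slope functions with $b(\nu)=b$ and $\langle\nu,h\rangle=-k$ that weakly decrease along the arrows. The arrows, $h$ and $\sigma_\nu$ are those of $\psi(\pi_p)$.
\end{corollary}
\begin{proof}
Combine (G1), Theorem~\ref{thm:main} and Corollary~\ref{cor:stalks}.
\end{proof}

If $\pi_p$ is generic, then $h=0$, so only $k=0$ occurs.

\subsection{Inert primes}

\begin{proof}[Proof of Proposition~\ref{prop:picard}]
Facts (G1) and (G4) also hold in this setting. Let $H$ be the hermitian space of signature $(2,1)$. Let $H'$ have signature $(0,3)$ and the same discriminant, so that $H$ and $H'$ are isomorphic at all finite places. The group $\G'$ of (G4) is $\mathrm{GU}(H')$. In odd dimension, a similitude group is generated by its centre and the unitary group. So it suffices to find an automorphic representation $\pi'$ of $\mathrm U(H')$, trivial at infinity, such that $\pi'^p$ does not occur in the discrete spectrum of $\mathrm U(H)$.

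Choose three automorphic characters of $\mathrm U(1)$ with weights $1,0,-1$ at infinity, trivial at $p$, and pairwise distinct at a second inert prime $q$. The sum of their base changes is a generic global parameter with centralizer $\mathcal S=\{\pm1\}^3$. We use the multiplicity formula of \cite[\S\S13.3, 14.6]{Rog}, in the formulation of \cite[\S1.7]{KMSW}. Each member of a local packet defines a character of $\mathcal S$. A member of the global packet is automorphic exactly when the product of these characters is trivial.

At infinity, the packet for $H$ has three members, and the packet for $H'$ consists of the trivial representation. These four representations give four distinct characters of $\mathcal S$. At $q$, the packet realizes all four characters with the prescribed value on $(-1,-1,-1)$. By adjusting the component at $q$, we find $\pi'_f$ in the packet such that $\pi'=\pi'_f\otimes1$ is automorphic for $\mathrm U(H')$. Then $\pi'_f\otimes\pi_\infty$ is not automorphic for $\mathrm U(H)$, for any $\pi_\infty$ in the packet.

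At $p$ the local centralizer is $\mathrm O(3)$, which is connected modulo $\pm1$. So the packet at $p$ has one member. A discrete representation of $\mathrm U(H)$ with component $\pi'^p$ would lie in our global packet, and hence would have finite part $\pi'_f$. We have just seen that this is impossible.
\end{proof}

\end{document}
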